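\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\title{Uniform spectral gap for full type $\mathrm{III}$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

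\begin{document}

\begin{abstract}
We prove that every faithful normal state on a full factor of type $\III_\lambda$, $0<\lambda\le 1$, satisfies a spectral gap inequality with two vectors and with constant $C\lambda^{-1/2}$, where $C$ is universal. The number of vectors and the exponent are optimal. The same holds for commutators with two elements of the factor, which gives a uniform version of the strong fullness conjecture of Houdayer, Marrakchi and Verraedt. The proof uses a multiplicative form of the Connes--St\o rmer theorem: any two faithful normal states on a type $\III_1$ factor are unitarily conjugate up to a factor $1+\varepsilon$ in the order of the predual.
\end{abstract}

\maketitle

\section{Introduction}

A $\II_1$ factor $M$ is \emph{full} when all its bounded central nets are asymptotically scalar. Connes showed in \cite[Theorem 2.1]{Co76} that this property is always witnessed by one inequality: there are $a_1,\dots,a_n\in M$ such that $\|x-\tau(x)\|_2^2\le\sum_k\|xa_k-a_kx\|_2^2$ for all $x\in M$. An arbitrary factor is called full if every bounded net which asymptotically commutes with each element of $M_*$ is asymptotically scalar in the strong topology \cite{Co74}. Factors of type $\III_0$ are never full \cite{Co74}, so a full type $\III$ factor is of type $\III_\lambda$ with $0<\lambda\le1$.

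The type $\III$ version of Connes' inequality is due to Marrakchi \cite[Theorem A]{Ma16}. On a full $\sigma$-finite type $\III$ factor, he constructs a faithful normal state $\varphi$ and vectors $\xi_1,\dots,\xi_n\in L^2(M)^+$ with $\xi_k^2\le\varphi$ such that
\[ \|x-\varphi(x)\|_\varphi^2\le\sum_k\|x\xi_k-\xi_kx\|^2\qquad(x\in M). \]
As he points out, the proof does not allow one to prescribe $\varphi$. He later showed that $\varphi$ can be taken isomorphic to a large corner of a given state \cite[Theorem 3.2]{Ma17}. The \emph{strong fullness conjecture} of Houdayer, Marrakchi and Verraedt \cite{HMV} asserts that, for some $\varphi$, the right hand side can be replaced by $\kappa\sum_k\|xa_k-a_kx\|_\varphi^2$ with $a_k\varphi a_k^*\le\varphi$. They proved it for factors with separable predual and an almost periodic state. Its main expected consequence, that the left and right representations of a full factor generate a $C^*$-algebra containing the compact operators, was obtained in general in \cite{Ma18}. None of these results bounds the number of elements or the constant independently of $M$.

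Our main result holds for every state, with two elements and a constant which depends only on the type.

\begin{letterthm}\label{main}
There is a universal constant $C$ with the following property. Let $M$ be a full $\sigma$-finite factor of type $\III_\lambda$, $0<\lambda\le1$, let $\varphi$ be any faithful normal state on $M$, and put $\kappa=C\lambda^{-1/2}$.
\begin{enumerate}
\item There are $\xi_1,\xi_2\in L^2(M)^+$ with $\xi_k^2\le\varphi$ such that for all $x\in M$,
\[ \|x-\varphi(x)\|_\varphi^2\le\kappa\big(\|x\xi_1-\xi_1x\|^2+\|x\xi_2-\xi_2x\|^2\big). \]
\item There are contractions $a_1,a_2\in M$ with $a_k\varphi a_k^*\le\varphi$ such that for all $x\in M$,
\[ \|x-\varphi(x)\|_\varphi^2\le\kappa\big(\|xa_1-a_1x\|_\varphi^2+\|xa_2-a_2x\|_\varphi^2\big). \]
\end{enumerate}
\end{letterthm}

Only the numerical value of $C$ is left undetermined. One vector or one element never suffices, and every type $\III_\lambda$ factor has a state which requires $\kappa\ge\lambda^{-1/2}/16$ (Proposition \ref{optimal}). The type $\III$ hypothesis is also necessary: every infinite dimensional semifinite factor has states without any spectral gap. On the other hand, full factors of type $\mathrm I_\infty$ and $\II_\infty$, which were left aside in \cite{Ma16}, do have some faithful state with a spectral gap (Proposition \ref{semifinite}). We do not obtain a uniform constant for $\II_1$ factors.

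In type $\III_1$, we pass from one state to all states by strengthening the transitivity theorem of Connes and St\o rmer \cite{CS78}. Their theorem gives approximation in norm, which is too weak to transport a spectral gap.

\begin{letterthm}\label{transitive}
Let $\varphi,\psi$ be faithful normal states on a factor $M$ of type $\III_1$. For every $\varepsilon>0$ there is a unitary $u\in M$ such that
\[ e^{-\varepsilon}\varphi\le u\psi u^*\le e^{\varepsilon}\varphi. \]
\end{letterthm}

The uniformity in Theorem \ref{main} has the following consequence.

\begin{lettercor}\label{ultra}
Let $M_i$ be full factors of type $\III_{\lambda_i}$ with $\inf_i\lambda_i>0$, and let $\varphi_i$ be faithful normal states on them. Then every Ocneanu ultraproduct $(M_i,\varphi_i)^\omega$ is a full factor.
\end{lettercor}

Section 2 fixes notation and lists the results that we quote, the main one being the theorem of \cite{Ma18} mentioned above. Theorem \ref{transitive} is proved in Section 3. In Section 4 we obtain a universal gap from a large family of elements which are almost fixed by the modular flow. This is related to the averaging property in Haagerup's work on the bicentralizer problem \cite{Ha87}, but we do not use the recent solution of that problem \cite{HM26}. In Section 5 we reduce the family to two elements. The first step there is the zig-zag construction of Reingold, Vadhan and Wigderson \cite{RVW}, in the quantum form of \cite{BST}. Section 6 contains the lower bounds and the applications.

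\tableofcontents

\section{Preliminaries}

Von Neumann algebras are $\sigma$-finite, except for the Groh--Raynaud ultraproduct in Section 6. \emph{Functionals} and \emph{states} are positive, normal and faithful. The letter $C$ denotes universal constants, which may change from line to line. As in \cite[Section 2]{Ma16}, we view $M_*$ and $L^2(M)$ as spaces of measurable operators. We write $L_a$ and $R_a$ for left and right multiplication on $L^2(M)$, and $\Ad(u)=L_uR_{u^*}$.

\subsection{Modular theory}
Let $H,H'$ be separable Hilbert spaces and let $\psi,\varphi$ be functionals on $M\ovt B(H)$ and $M\ovt B(H')$. The notation $x:\psi\to\varphi$ means that $x\in M\ovt B(H,H')$ and that we use the flow $\sigma_t(x)=\varphi^{\ri t}x\psi^{-\ri t}$. By \cite[Section VIII.3]{Ta03},
\begin{equation}\label{dom}
x\psi x^*\le K^2\varphi\iff x\psi^{1/2}=\varphi^{1/2}b\ \text{ for some $b$ with }\|b\|\le K .
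\end{equation}
This holds exactly when $t\mapsto\sigma_t(x)$ has a bounded weakly continuous extension to $0\le\operatorname{Im}z\le\frac12$, holomorphic inside, with $\|\sigma_{\ri/2}(x)\|\le K$. In that case $b=\sigma_{\ri/2}(x)$. Likewise $x^*\varphi x\le K^2\psi$ corresponds to $\|\sigma_{-\ri/2}(x)\|\le K$.

Put $\Lip(x)=\sup_{t\ne0}\|\sigma_t(x)-x\|/|t|$. The Gaussian mean $\widetilde x=\pi^{-1/2}\int e^{-t^2}\sigma_t(x)\,dt$ is entire, and
\begin{equation}\label{smooth}
\sup_{|z|\le10}\|\sigma_z(\widetilde x)-x\|\le C\sup_{|t|\le1}\|\sigma_t(x)-x\|\le C\Lip(x).
\end{equation}
For any positive injective self-adjoint operator $\Delta$, functional calculus gives
\begin{equation}\label{imag}
\|(\Delta^{\ri t}-1)\eta\|\le4(1+|t|)\,\|(\Delta^{1/2}-1)\eta\|.
\end{equation}

We say that an isometry $V:\psi\to\varphi$ has \emph{distortion at most $t$} if $V\psi V^*\le e^t\varphi$ and $V^*\varphi V\le e^t\psi$. Distortion is subadditive under composition.

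\begin{lem}\label{lip}
A unitary $u$ of distortion at most $t$ satisfies $\Lip(u)\le t$.
\end{lem}
\begin{proof}
By the three lines theorem, $\|\sigma_{\ri y}(u)\|\le e^{t|y|}$ for $|y|\le\frac12$. Since $u^*\sigma_s(u)$ is unitary for real $s$, its derivative at $0$ is $\ri h$ with $h=h^*$. Then $u^*\sigma_{\ri y}(u)=1-yh+O(y^2)$, so $\|h\|\le t$. The derivative of $\sigma_s(u)$ has norm $\|h\|$ at every real $s$.
\end{proof}

When a state $\varphi$ on $M$ is fixed, we write $\xi=\varphi^{1/2}$, $\Delta$ for its modular operator and $P$ for the projection onto $\C\xi$. If $a\xi=\xi b$ with $a,b\in M$, we put
\[ a^\flat=b,\qquad\|a\|_\flat=\max(\|a\|,\|a^\flat\|),\qquad\partial_a=L_a-R_{a^\flat}. \]
Then $\partial_a(x\xi)=[a,x]\xi$ and $\Delta^{\ri t}\partial_a\Delta^{-\ri t}=\partial_{\sigma_t(a)}$, and $(a^\flat)^*\xi=\xi a^*$. An element is \emph{band-limited} if its Arveson spectrum is compact.

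\subsection{Type $\III_\lambda$ factors}
We use the following facts from \cite{Co73}; see also \cite[Chapter XII]{Ta03}. If $M$ is of type $\III_1$, then $\sigma_t$ is outer for all $t\ne0$. Let $M$ be of type $\III_\lambda$ with $0<\lambda<1$, and put $\ell=|\log\lambda|$ and $T=2\pi/\ell$. Then $\sigma_t$ is inner exactly when $t\in T\Z$. A functional $\psi$ is called \emph{periodic} if $\sigma^\psi_T=\mathrm{id}$. In that case $N=M_\psi$ is a $\II_1$ factor, $N'\cap M=\C$, and there is an isometry $v$ with $\sigma_t^\psi(v)=\lambda^{\ri t}v$. Consequently:
\begin{equation}\label{eigen}
\parbox{0.85\textwidth}{projections $f,f'\in N$ with $\psi(f')=\lambda^k\psi(f)$, $k\in\Z$, are the source and range of a partial isometry $w$ with $\sigma^\psi_t(w)=\lambda^{\ri kt}w$.}
\end{equation}
Every functional on $M$ has the form $\psi(h\,\cdot)$ with $\psi$ periodic, $h\in M_\psi$ and $\lambda\le h\le1$.

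\subsection{Full factors and spectral gap}
Let $\mathcal C(M)$ be the $C^*$-algebra generated by the operators $L_x$ and $R_y$, $x,y\in M$.

\begin{theo}[{\cite[Theorem A]{Ma18}}]\label{compact}
A factor $M$ is full if and only if $\mathcal C(M)$ contains the compact operators on $L^2(M)$.
\end{theo}

We say that a state \emph{has constant $\kappa$} if it satisfies (1) and (2) of Theorem \ref{main} with this $\kappa$.

\begin{lem}\label{transfer}
If the state $\Phi$ has constant $\kappa$ and the state $\varphi$ satisfies $K^{-1}\Phi\le\varphi\le K\Phi$, then $\varphi$ has constant $K^4\kappa$.
\end{lem}
\begin{proof}
Use $\|x-\varphi(x)\|_\varphi=\inf_{c\in\C}\|x-c\|_\varphi$, and replace $\xi_k$ and $a_k$ by $K^{-1/2}\xi_k$ and $K^{-1}a_k$.
\end{proof}

For a finitely supported probability measure $\mu$ on the unit ball of $M$, put
\[ D_\mu=\int|L_a-R_a|^2\,d\mu(a),\qquad\text{so that }0\le D_\mu\le4. \]
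Let $\nu$ be supported on unitaries and put $S=1-\frac14D_\nu=\frac14\int(2+\Ad(u)+\Ad(u^*))\,d\nu(u)$. Expanding $S^m$ gives a probability measure $\nu_m$, supported on words of length at most $m$ in these unitaries and their inverses, such that
\begin{equation}\label{power}
D_{\nu_m}=2(1-S^m).
\end{equation}

Finally, we recall a standard source of quantum expanders (see for instance \cite{FJP}). Fix a finite generating set $\Sigma$ of $\mathrm{SL}_3(\Z)$. By property (T), in every unitary representation of this group,
\begin{equation}\label{T}
\dist(\eta,\{\text{invariant vectors}\})^2\le C\sum_{g\in\Sigma}\|g\eta-\eta\|^2 .
\end{equation}
Let $\mathcal D=\{p^2+p: p\text{ prime}\}$. For $k=p^2+p$, the functions of sum zero on $\mathbb P^2(\mathbb F_p)$ form an irreducible representation $\pi_k$ of dimension $k$. The ratio of consecutive elements of $\mathcal D$ tends to $1$.

\section{Multiplicative transitivity}

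In this section $M$ is of type $\III_1$, and functionals live on amplifications $M\ovt B(H)$ with $H$ separable. We can thus form direct sums, and there are unitaries between any two functionals. We use the Connes--St\o rmer theorem in the following form: if $\varphi(1)=\psi(1)$, there are unitaries $u_n$ with $\|u_n\psi u_n^*-\varphi\|\to0$ (\cite{CS78}, and \cite{HS90} for non-separable preduals).

The first lemma turns a norm approximation into an isometry of small distortion, at the cost of an extra summand of small mass.

\begin{lem}\label{leak}
Suppose that $\|\varphi_n-\psi\|\to0$ and let $\varepsilon>0$. For $n$ large, there are a functional $\chi$ with $\chi(1)<\varepsilon$ and an isometry $W=\binom cd:\psi\to\varphi_n\oplus\chi$ of distortion less than $\varepsilon$, such that $\|(c-1)\psi^{1/2}\|<\varepsilon$.
\end{lem}
\begin{proof}
Call a bounded sequence \emph{slow} if $\sup_{|t|\le1}\|\sigma_t(x_n)-x_n\|\to0$, for the relevant flows. Products, adjoints and continuous functional calculus preserve this property. By the Powers--St\o rmer inequality, there is a sequence $T_n\to\infty$ with $T_n\|\varphi_n^{1/2}-\psi^{1/2}\|\to0$. The contractions
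\[ w_n=\frac1{T_n}\int_0^{T_n}\varphi_n^{\ri t}\psi^{-\ri t}\,dt:\psi\to\varphi_n \]
form a slow sequence. By \eqref{imag} for the relative modular operator, $w_n\to1$ strongly. Hence $b_n=1-w_n^*w_n$ is slow and tends to $0$ strongly.

Fix $0<\delta<1$ with $\delta^2\psi(1)<\varepsilon$, and define on $[0,1]$
\[ f_1(s)=(1-\min(s,\delta))^{-1/2},\quad f_2(s)=\Big(\frac{\max(s-\delta,0)}{1-\delta}\Big)^{1/2},\quad g(s)=\min\Big(1,\delta+\frac s\delta\Big). \]
We have $(1-s)f_1(s)^2+f_2(s)^2=1$ and $gf_2=f_2$. Therefore
\[ X_n=\binom{w_nf_1(b_n)}{f_2(b_n)}:\psi\to\varphi_n\oplus\psi \]
is a slow sequence of isometries, and $G_n=1\oplus g(b_n)$ is slow and satisfies $G_n\ge\delta$ and $G_nX_n=X_n$.

Put $W_n=\widetilde X_n(\widetilde X_n^*\widetilde X_n)^{-1/2}$. By \eqref{smooth} and holomorphic functional calculus, $W_n$ and $\widetilde G_n^{\pm1}$ are analytic on the strip $|\operatorname{Im}z|\le1$ for $n$ large. Moreover $\sigma_z(W_n)-X_n$ and $\sigma_z(\widetilde G_n^{\pm1})-G_n^{\pm1}$ tend to $0$ in norm for $|z|\le1$. Thus
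\[ \|\sigma_{\ri/2}(\widetilde G_n^{-1}W_n)\|\to1\quad\text{and}\quad\|\sigma_{-\ri/2}(\widetilde G_nW_n)\|\to1. \]
By \eqref{dom}, the distortion of $W_n:\psi\to\widetilde G_n(\varphi_n\oplus\psi)\widetilde G_n$ tends to $0$. This target is $\varphi_n\oplus\chi_n$ with $\chi_n(1)\to g(0)^2\psi(1)<\varepsilon$. Since $f_1(0)=1$, the first entry of $W_n$ tends to $1$ strongly.
\end{proof}

The extra summand can be made as small as we like by an isometry close to the identity.

\begin{lem}\label{shrink}
Let $\varphi$ be a state, let $\chi$ be a functional with $\chi(1)=\delta^2<1$, and let $\varepsilon>0$. There are a functional $\chi'$ with $\chi'(1)<\varepsilon$ and an isometry $W:\varphi\oplus\chi\to\varphi\oplus\chi'$ of distortion at most $2\delta$, whose upper left entry $w$ satisfies $\|(w-1)\xi\|\le3\sqrt\delta$.
\end{lem}
\begin{proof}
Apply the Connes--St\o rmer theorem to $\varphi$ and $\delta\varphi\oplus(1-\delta)\varphi$. We get projections $q_n$ with $\varphi(q_n)\to\delta$ and $\|[q_n,\xi]\|\to0$. Put $\varphi_n=\varphi+\delta\,\xi q_n\xi$. Then $\varphi\le\varphi_n\le(1+\delta)\varphi$, and
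\[ \|\varphi_n-q_n^\perp\varphi q_n^\perp-(1+\delta)q_n\varphi q_n\|\to0. \]
The masses of $q_n\varphi q_n\oplus\chi$ and $(1+\delta)q_n\varphi q_n$ have the same limit. A second application of the theorem therefore gives unitaries $v_n:\varphi\oplus\chi\to\varphi_n$, equal to the identity on $q_n^\perp$, such that $\|v_n^*\varphi_nv_n-\varphi\oplus\chi\|\to0$.

Apply Lemma \ref{leak} to this convergence, with tolerance $\min(\varepsilon,\delta/2)$, and compose the resulting isometry with $v_n\oplus1$. Replacing the target $\varphi_n$ by $\varphi$ adds at most $\delta$ to the distortion. Finally $\|(w-1)\xi\|\le\delta/2+2\varphi(q_n)^{1/2}\le3\sqrt\delta$ for $n$ large.
\end{proof}

Let $d(\varphi,\psi)\in[0,\infty]$ be the infimum of the distortions of unitaries $\psi\to\varphi$. This is a pseudometric, with $d(c\varphi,\varphi)\le|\log c|$ and $d(\varphi\oplus\chi,\psi\oplus\chi)\le d(\varphi,\psi)$.

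\begin{lem}\label{split}
For all states $\varphi,\psi$ and all $\varepsilon>0$, there is a functional $\chi$, possibly zero, such that $d(\varphi,\psi\oplus\chi)\le\varepsilon$.
\end{lem}
\begin{proof}
Let $0<t<1$. The Connes--St\o rmer theorem and Lemma \ref{leak} give an isometry $V_0:\psi\to\varphi\oplus\chi_0$, with distortion and $\chi_0(1)$ as small as we wish. Lemma \ref{shrink} then gives isometries $W_j:\varphi\oplus\chi_{j-1}\to\varphi\oplus\chi_j$, with $\delta_j=\chi_j(1)^{1/2}$ decreasing as fast as we wish. We arrange that $\sum_j\sqrt{\delta_j}<\infty$ and that every $V_j=W_j\cdots W_1V_0=\binom{c_j}{d_j}$ has distortion at most $t$. Then
\[ c_j\psi c_j^*\le e^t\varphi,\qquad c_j^*\varphi c_j\le e^t\psi,\qquad d_j\psi d_j^*\le e^t\chi_j. \]
It follows that $\|d_j\psi^{1/2}\|\le2\delta_j$ and $\|(c_{j+1}-c_j)\psi^{1/2}\|\le6\sqrt{\delta_j}+2\delta_j$. So $c_j$ converges strongly to an isometry $V:\psi\to\varphi$. The first two inequalities pass to the limit by weak lower semicontinuity of the Hilbert norm. Thus $V$ has distortion at most $t$.

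Let $p=VV^*$. Then $e^{-t}V\psi V^*\le p\varphi p\le e^tV\psi V^*\le e^{2t}\varphi$. Hence $E=p^\flat$ is an idempotent of norm at most $e^t$. Writing it as a triangular matrix gives $\|2E-1\|\le K:=1+2(e^{2t}-1)^{1/2}$. For $s=2p-1$ this means that $s\varphi s\le K^2\varphi$, and conjugating by $s$ gives $\varphi\le K^2s\varphi s$. So $p\varphi p+p^\perp\varphi p^\perp=\frac12(\varphi+s\varphi s)$ lies between $K^{-2}\varphi$ and $K^2\varphi$. With $\chi$ a copy of $p^\perp\varphi p^\perp$, we get $d(\varphi,\psi\oplus\chi)\le t+2\log K$, which tends to $0$ with $t$.
\end{proof}

We conclude with Pe\l czy\'nski's decomposition method.

\begin{proof}[Proof of Theorem \ref{transitive}]
Let $0<t<1$ and choose $\chi$ with $d(\varphi,\psi\oplus\chi)\le\log(1+t^2)$. Then $\chi(1)\le t^2$. The functional $\Omega=\bigoplus_{k\ge1}e^{-kt}\chi$ has mass at most $t$ and satisfies $d(\chi\oplus\Omega,\Omega)\le t$. Lemma \ref{split}, applied to $\psi$ and the normalization of $\psi\oplus\Omega$, gives $\chi'$ with $d(\psi,\psi\oplus\Omega\oplus\chi')\le2t$. Going through $\psi\oplus\chi\oplus\Omega\oplus\chi'$ and $\psi\oplus\Omega\oplus\chi'$, we obtain $d(\psi\oplus\chi,\psi)\le2t+t+2t$. Hence $d(\varphi,\psi)\le6t$.
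\end{proof}

\section{Spectral gap from almost invariant elements}

We start with a gap whose constants are not controlled, but which is stable under twisting by the modular flow. For $a$ band-limited and $\tau\in\R$, put $\partial_a^\tau=L_a-R_{\sigma_\tau(a^\flat)}$. The use of averaged states on $B(L^2(M))$ below is inspired by \cite{Ma18}.

\begin{lem}\label{twisted}
Let $M$ be a full factor and $\varphi$ a state on $M$. Assume that $M$ is of type $\III_1$, or that $M$ is of type $\III_\lambda$, $0<\lambda<1$, and $\varphi$ is periodic. For all $\tau_0,\gamma>0$ there is a finite set $F$ of band-limited elements such that
\[ 1-P\le\gamma+\sum_{a\in F}|\partial_a^\tau|^2\qquad\text{for all }|\tau|\le\tau_0. \]
\end{lem}
\begin{proof}
Suppose not. Elements of $F$ can be rescaled, and $\tau\mapsto\partial_a^\tau$ is norm continuous. So compactness gives $\tau\in\R$ and a state $\Psi$ on $B(L^2(M))$, not necessarily normal or faithful, such that $\Psi(P)\le1-\gamma$ and
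\begin{equation}\label{rel}
\Psi(|\partial_a^\tau|^2)=0\qquad\text{for all band-limited }a.
\end{equation}

Assume first that $M$ is of type $\III_1$. We claim that $\Psi(L_x)=\varphi(x)$ for band-limited $x$. Let $y$ be band-limited and $\delta>0$. The functional $\psi=y\varphi y^*+\delta\varphi$ has mass $m=\varphi(y^*y)+\delta$, and lies between two positive multiples of $\varphi$. Theorem \ref{transitive} gives a unitary $u$ with $e^{-\delta}m\varphi\le u\psi u^*\le e^\delta m\varphi$. In particular $u:\varphi\to\varphi$ has finite distortion. By Lemma \ref{lip}, $a=uy$ is a norm continuous element for $\sigma$, and by \eqref{dom}, $\|a^\flat\|^2\le e^\delta m$. The Fej\'er means $a_k$ of $a$ are band-limited, converge to $a$ in norm and satisfy $\|a_k^\flat\|\le\|a^\flat\|$. By \eqref{rel},
\[ \Psi(L_{y^*y})=\lim_k\Psi(L_{a_k^*a_k})\le\|a^\flat\|^2\le e^\delta(\varphi(y^*y)+\delta). \]
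So $\Psi\circ L\le\varphi$ on the $C^*$-algebra generated by the band-limited elements. Both sides take the value $1$ at the identity, so they are equal, which proves the claim. In the periodic case, \eqref{rel} shows that $\Psi\circ L$ is tracial on $N=M_\varphi$, so it equals $\varphi$ on $N$.

Define $\Psi'(X)=\Psi\big(\int\Delta^{\ri s}X\Delta^{-\ri s}\,d\rho(s)\big)$, where the integral is taken weakly. The probability measure $\rho$ is a Fej\'er kernel in the first case, and is uniform on $[0,T]$ in the second. Then $\Psi'(P)=\Psi(P)$, and $\Psi'$ satisfies \eqref{rel} by norm continuity. Averaging by $\rho$ maps $M$ into the band-limited elements, respectively into $N$. Hence $\Psi'(L_x)=\varphi(x)$ for all $x\in M$. Since $\Psi(R_{\sigma_\tau(a^\flat)})=\Psi(L_a)$, we also get $\Psi'(R_y)=\varphi(y)$ for all $y\in M$. For $y=\sigma_\tau(a^\flat)$ with $a$ band-limited, \eqref{rel} gives
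\[ \Psi'(L_xR_y)=\Psi'(L_{xa})=\langle x\xi\sigma_{-\tau}(y),\xi\rangle . \]
The outer terms are then equal for all $y\in M$, by the Cauchy--Schwarz inequality and the normality of $\Psi'\circ R$.

By uniqueness of the GNS representation, $L_xR_y\mapsto L_xR_{\sigma_{-\tau}(y)}$ extends to an endomorphism $\alpha$ of $\mathcal C(M)$. It is invertible, with inverse $X\mapsto\Delta^{\ri\tau}J\alpha(JXJ)J\Delta^{-\ri\tau}$, where $J\eta=\eta^*$. We now argue as in \cite{Ma18}. By Theorem \ref{compact}, the compact operators form the smallest nonzero closed ideal of $\mathcal C(M)$, so $\alpha$ is implemented by a unitary. This unitary commutes with every $L_x$, hence $\sigma_\tau$ is inner. In both cases this forces $\sigma_\tau=\mathrm{id}$. Therefore $\Psi'=\langle\,\cdot\,\xi,\xi\rangle$ on $\mathcal C(M)$. As $P\in\mathcal C(M)$, we get $\Psi(P)=1$, a contradiction.
\end{proof}

In the periodic case the centralizer already has a spectral gap. For separable preduals this is a special case of the theorem of \cite{HMV} on almost periodic states.

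\begin{prop}\label{periodic}
Let $\varphi$ be a periodic state on a full type $\III_\lambda$ factor $M$, $0<\lambda<1$. There is a finitely supported probability measure $\mu$ on the unitaries of $N=M_\varphi$ such that $D_\mu\ge1-P$.
\end{prop}
\begin{proof}
By \eqref{power}, it is enough to find such a measure $\nu$ with $D_\nu\ge c(1-P)$ for some $c>0$. If there is none, some representation of $\mathcal C(M)$ has an $N$-central unit vector killed by $P$. This representation is the sum of a multiple of $L^2(M)$ and of a representation $H$ which kills the compact operators. Since $N'\cap M=\C$, polar decomposition and the Connes cocycle show that the $N$-central vectors of $L^2(M)$ are the multiples of $\xi$. So the space $H^N$ of $N$-central vectors in $H$ is nonzero.

Let $v$ be an isometry with $\sigma_t(v)=\lambda^{\ri t}v$. Then $vNv^*\subset N$ and $\varphi(vv^*)=\lambda$. By uniqueness of the trace on $N$, the map $\beta(\eta)=\lambda^{-1/2}v^*\eta v$ is an isometry of $H^N$. So there are unit vectors $\eta_n\in H^N$ and $\tau\in[0,T]$ with $\beta(\eta_n)-\lambda^{-\ri\tau}\eta_n\to0$. For $\eta\in H^N$ we have $v\beta(\eta)=\eta v^\flat$ and $v^*\eta=\beta(\eta)(v^*)^\flat$. Hence $\partial^\tau_a\eta_n\to0$ for $a\in N\cup\{v,v^*\}$. By the Leibniz rule this holds on the algebra generated by these elements, which contains every band-limited element. Since $P=0$ on $H$, this contradicts Lemma \ref{twisted} with $\gamma=\frac12$.
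\end{proof}

In type $\III_1$ there may be no state whose centralizer is known to have a gap, and the elements given by Lemma \ref{twisted} may have a large spectrum. We cancel their frequencies against a matrix state whose mass is spread evenly over many scales, as in the embezzling states of \cite{vDH}.

\begin{prop}\label{slowgap}
Let $M$ be a full type $\III_1$ factor and $0<\varepsilon\le\frac1{10}$. There are a state $\Phi$ on $M$ and a finitely supported probability measure $\mu$ on the contractions $a$ with $\Lip(a)\le\varepsilon$ for $\Phi$, such that
\[ \langle D_\mu\zeta,\zeta\rangle\ge\tfrac1{200}\|\zeta\|^2\qquad\text{for all }\zeta\perp\Phi^{1/2}. \]
\end{prop}
\begin{proof}
Fix a state $\varphi$ on $M$. Let $F$ be given by Lemma \ref{twisted} for $\tau_0=2\pi/\varepsilon$ and $\gamma=\frac1{20}$. We may assume that $0\notin F$. Let $[-R,R]$ contain the spectra of its elements. For every integer $n$ we construct $\Phi$ and $\mu$ on a matrix algebra over $M$, which is isomorphic to $M$, and we show that they work when $n$ is large. The symbols $O$ and $o$ refer to $n\to\infty$, with $F$ and $\varepsilon$ fixed.

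\medskip\noindent\emph{Step 1: the state.}
Put $\delta=\log(1+1/n)$, $I=\{0,\dots,n^2-1\}$ and $m_j=n^{n^2}e^{j\delta}\in\N$ for $j\in I$. In $\ell^2(\Z)\otimes\ell^2(\N)$, let $p_j$ be the projection onto $e_j\otimes\C^{m_j}$, which we call level $j$. Put $p=\sum_{j\in I}p_j$ and let $K$ be its range. Let $\omega$ be the state on $B(K)$ with density $\sum_jp_j/(n^2m_j)$, and put $\Phi=\varphi\otimes\omega$. Each level has mass $n^{-2}$. If $V$ is the shift $e_j\mapsto e_{j+1}$ and $V_r=p(V^r\otimes1)p$, then $\sigma^\omega_t(V_r)=e^{-\ri r\delta t}V_r$.

Let $H_0\subset L^2(M)\otimes\mathrm{HS}(K)$ be the space of vectors
\[ \zeta=\sum_{j\in I}\eta_j\otimes m_j^{-1/2}p_j,\qquad\|\zeta\|^2=\sum_j\|\eta_j\|^2 . \]
We put $\eta_j=0$ for $j\notin I$. For $\zeta\in H_0$ and a finitely supported family $x_r\in M$, a direct computation gives
\begin{equation}\label{comm}
\Big\|\Big[\sum_rx_r\otimes V_r,\zeta\Big]\Big\|^2=\sum_{j,\,j+r\in I}\min(1,e^{r\delta})\,\|x_r\eta_j-e^{-r\delta/2}\eta_{j+r}x_r\|^2 .
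\end{equation}

\medskip\noindent\emph{Step 2: three families of unitaries with $\Lip=O(1/n)$.}

(a) The signed permutation matrices preserving each level form a finite group in the centralizer of $\Phi$. The average of $\Ad(u)$ over this group is the projection $E$ onto $H_0$.

(b) By Theorem \ref{transitive}, there are unitaries $w_j$ of distortion at most $1/n$ from level $j$ onto level $0$. The unitaries $U_s=\sum_jw_{j+s}^*w_j$, with indices modulo $n^2$, form a cyclic group, and $\Lip(U_s)\le2/n$ by Lemma \ref{lip}. The average $Z$ of the $\Ad(U_s)$ is a projection. Since $U_sp_jU_s^*=p_{j+s}$, the norm $\|p_jZ\zeta\|$ does not depend on $j$. Let $Q$ be the projection onto the span of the vectors $p_j\Phi^{1/2}$. By the Powers--St\o rmer inequality, $\Ad(U_s)$ sends $p_j\Phi^{1/2}$ to a vector of block $j+s$ which is equal to $p_{j+s}\Phi^{1/2}$ up to a relative error $O(n^{-1/2})$. The blocks are orthogonal, so
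\begin{equation}\label{ZQ}
\|ZQ-P_\Phi\|=o(1),
\end{equation}
where $P_\Phi$ is the projection onto $\C\Phi^{1/2}$.

(c) Let $f(\theta)=(\sin(\theta/2)/(\theta/2))^2$. It satisfies $\sum_kf(\theta+2\pi k)=1$. For $a\in M$ with spectrum in $[-R,R]$, put
\[ a_r=\frac1{2\pi}\int_\R f(\theta)e^{-\ri r\theta}\sigma_{\theta/\delta}(a)\,d\theta,\qquad\check a(\theta)=\sum_{r\in\Z}a_re^{\ri r\theta}. \]
By Poisson summation, $\check a(\theta)=\sum_kf(\theta+2\pi k)\,\sigma_{(\theta+2\pi k)/\delta}(a)$. Hence
\begin{equation}\label{symbol}
\|\check a(\theta)\|\le\|a\|,\qquad\|\check a(\theta)-\sigma_{\theta/\delta}(a)\|\le2(1-f(\theta))\|a\| .
\end{equation}
In particular $\sum_ra_r^*a_r$ and $\sum_ra_ra_r^*$ are at most $\|a\|^2$. The element $a_r$ has spectrum in $[(r-1)\delta,(r+1)\delta]$, and vanishes if $|r|\delta>R+\delta$. With $b=a^\flat$ we have $b_r=(a_r)^\flat$, and Bernstein's inequality gives $\|b_r-e^{-r\delta/2}a_r\|=O(\delta)$ uniformly in $r$. Summing over the $O(1/\delta)$ relevant values of $r$,
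\begin{equation}\label{bern}
\sum_r\|b_r-e^{-r\delta/2}a_r\|^2=O(\delta).
\end{equation}
Put $G_a=\sum_ra_r\otimes V_r$. It is a compression of the convolution operator with symbol $\check a$, so $\|G_a\|\le\|a\|$. The operator $\sigma_t^\Phi(G_a)$ comes in the same way from the symbol
\[ \sigma_t(\check a(\theta-t\delta))=\sum_kf(\theta-t\delta+2\pi k)\,\sigma_{(\theta+2\pi k)/\delta}(a). \]
Since $\sum_k|f'(\theta+2\pi k)|$ is bounded, $\Lip(G_a)=O(\delta)$. The third family consists of the unitaries $e^{\ri h/\|a\|}$, where $a\in F$ and $h$ is the real or the imaginary part of $G_a$. By the joint spectral theorem for $L_h$ and $R_h$, we have $\|[h,\zeta]\|\le2\|a\|\,\|[e^{\ri h/\|a\|},\zeta]\|$.

\medskip\noindent\emph{Step 3: the measure.}
Let $\nu$ be the average of the uniform measures on these three families. Put $S=1-\frac14D_\nu$ and $m=\lfloor\sqrt n\rfloor$. The measure $\nu_m$ of \eqref{power} is supported on unitaries with $\Lip=O(n^{-1/2})$. Let $\nu'$ be the uniform measure on the contractions $1\otimes V_r$, $0\le r\le\varepsilon/\delta$, which satisfy $\Lip\le\varepsilon$. We take $\mu=\frac12(\nu_m+\nu')$.

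Suppose that for infinitely many $n$ there is a unit vector $\zeta_0\perp\Phi^{1/2}$ with $\langle D_\mu\zeta_0,\zeta_0\rangle<\frac1{200}$. By \eqref{power}, $\|\zeta_0-S^m\zeta_0\|\le0.1$. On the other hand $S^mD_\nu S^m=4S^{2m}(1-S)\le2/m$, so $S^m\zeta_0$ is invariant up to $o(1)$ under $E$, $Z$ and the third family. Hence $\zeta=ES^m\zeta_0\in H_0$ satisfies $\|\zeta\|\le1$ and
\begin{equation}\label{zeta}
\|\zeta-\zeta_0\|\le0.1+o(1),\qquad\|Z\zeta-\zeta\|=o(1),\qquad\|[G_a,\zeta]\|=o(1)\quad(a\in F).
\end{equation}
Since $D_{\nu'}\le4$, we also have $\langle D_{\nu'}\zeta,\zeta\rangle^{1/2}\le0.3+o(1)$. Let $(\eta_j)$ be the coordinates of $\zeta$. By (b) and \eqref{zeta},
\begin{equation}\label{bdry}
\sum_{j\in I'}\|\eta_j\|^2=o(1)\qquad\text{uniformly over sets $I'$ of $O(n)$ levels.}
\end{equation}

\medskip\noindent\emph{Step 4: Fourier analysis.}
Put $\widehat\eta(\vartheta)=\sum_je^{-\ri j\vartheta}\eta_j$ for $\vartheta\in[-\pi,\pi]$, and normalize $d\vartheta$ to have mass $1$. Then
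\[ \|(1-Q)\zeta\|^2=\int\|(1-P)\widehat\eta(\vartheta)\|^2\,d\vartheta. \]

First let $|\vartheta|>\tau_0\delta$. The mean of $e^{\ri r\vartheta}$ over $0\le r\le\varepsilon/\delta$ has modulus at most $\pi\delta/(\varepsilon|\vartheta|)\le\frac12$, so the mean of $|1-e^{\ri r\vartheta}|^2$ is at least $1$. For these $r$, \eqref{comm} and \eqref{bdry} give
\[ \Big(\sum_{j\in\Z}\|\eta_j-\eta_{j+r}\|^2\Big)^{1/2}\le\|[1\otimes V_r,\zeta]\|+\frac\varepsilon2+o(1). \]
Taking the quadratic mean over $r$ and using Parseval's identity, we get
\begin{equation}\label{high}
\int_{|\vartheta|>\tau_0\delta}\|\widehat\eta(\vartheta)\|^2\,d\vartheta\le(0.35)^2+o(1).
\end{equation}

Now let $a\in F$ and $b=a^\flat$. In \eqref{comm} for $G_a$, the weights of the nonzero terms are at least $e^{-R-1}$. So \eqref{zeta} and \eqref{bern} show that $\sum_{j,\,j+r\in I}\|a_r\eta_j-\eta_{j+r}b_r\|^2=o(1)$. The nonzero terms with exactly one of $j,j+r$ in $I$ involve only $O(n)$ levels. By \eqref{bdry} and the bounds on $\sum a_r^*a_r$ and $\sum b_rb_r^*$, they also add up to $o(1)$. Parseval's identity in $(j,r)\in\Z^2$ now gives
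\begin{equation}\label{parseval}
\iint\|\check a(\theta)\widehat\eta(\vartheta)-\widehat\eta(\vartheta)\check b(\theta+\vartheta)\|^2\,d\theta\,d\vartheta=o(1).
\end{equation}
Conjugate the inequality of Lemma \ref{twisted} by $\Delta^{\ri\theta/\delta}$, with $\tau=\vartheta/\delta$, and use \eqref{symbol}. We find $\theta_0>0$, depending only on $F$, such that for $n$ large, $|\theta|\le\theta_0$ and $|\vartheta|\le\tau_0\delta$,
\[ \|(1-P)\widehat\eta(\vartheta)\|^2\le2\gamma\|\widehat\eta(\vartheta)\|^2+2\sum_{a\in F}\|\check a(\theta)\widehat\eta(\vartheta)-\widehat\eta(\vartheta)\check b(\theta+\vartheta)\|^2 . \]
Averaging over $|\theta|\le\theta_0$, integrating in $\vartheta$ and using \eqref{parseval}, we get
\[ \int_{|\vartheta|\le\tau_0\delta}\|(1-P)\widehat\eta(\vartheta)\|^2\,d\vartheta\le0.1+o(1). \]

Together with \eqref{high}, this shows that $\|(1-Q)\zeta\|\le0.5$ for $n$ large. By \eqref{ZQ} and \eqref{zeta},
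\[ 0.9-o(1)\le\|Z\zeta\|\le\|P_\Phi\zeta\|+\|(1-Q)\zeta\|+o(1)\le0.6+o(1), \]
which is a contradiction.
\end{proof}

\section{Uniform spectral gap}

We first bound the number of elements by a zig-zag construction.

\begin{lem}\label{zigzag}
Let $\varphi$ be a state on $M$ and suppose that $\langle D_\mu\eta,\eta\rangle\ge\frac1{200}\|\eta\|^2$ for all $\eta\perp\xi$. For every large enough $k\in\mathcal D$, there are $|\Sigma|+1$ contractions $a_j$ in $(M\otimes M_k(\C),\varphi\otimes\tr)$, with $\Lip(a_j)\le\max_{a\in\operatorname{supp}\mu}\Lip(a)$, such that
\[ \|\eta\|^2\le C\sum_j\|[a_j,\eta]\|^2\qquad\text{for all }\eta\perp(\varphi\otimes\tr)^{1/2}. \]
\end{lem}
\begin{proof}
For $k$ large, choose $x_1,\dots,x_k\in\operatorname{supp}\mu$ whose empirical measure $\mu'$ satisfies $\mu'\ge\mu/2$. Take $A=\operatorname{diag}(x_1,\dots,x_k)$ and the unitaries $1\otimes\pi_k(g)$, $g\in\Sigma$. Write $\eta=\eta_0\otimes\tr^{1/2}+\eta_1$ with $\eta_1\perp L^2(M)\otimes\tr^{1/2}$. Then $\eta_0\perp\xi$. By \eqref{T} and Schur's lemma, $\|\eta_1\|^2\le C\sum_g\|[1\otimes\pi_k(g),\eta]\|^2$. Moreover
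\[ \tfrac1{20}\|\eta_0\|\le\langle D_{\mu'}\eta_0,\eta_0\rangle^{1/2}=\|[A,\eta_0\otimes\tr^{1/2}]\|\le\|[A,\eta]\|+2\|\eta_1\|.\qedhere \]
\end{proof}

\begin{lem}\label{periodicfew}
For every periodic state $\psi$ on a full type $\III_\lambda$ factor $M$, $0<\lambda<1$, there are $|\Sigma|+3$ contractions $a_j\in M_\psi$ such that $\dist(\eta,\C\psi^{1/2})^2\le C\sum_j\|[a_j,\eta]\|^2$ for all $\eta\in L^2(M)$.
\end{lem}
\begin{proof}
By Proposition \ref{periodic}, Lemma \ref{zigzag} applies with $\Lip=0$. Choose a large integer $s$ and $k\in\mathcal D$ with $\frac12\le k\lambda^s\le1$. By \eqref{eigen}, there are isometries $v_1,\dots,v_k$ with orthogonal ranges and $\sigma_t(v_i)=\lambda^{\ri st}v_i$. The projection $e=\sum_iv_iv_i^*\in M_\psi$ has trace $k\lambda^s\ge\frac12$. The map $x\otimes e_{ij}\mapsto v_ixv_j^*$ identifies $\psi\otimes\tr$ with a multiple of $e\psi$ on $eMe$. So Lemma \ref{zigzag} gives contractions in $eM_\psi e$ whose commutators with $\eta$ control the distance from $e\eta e$ to some vector $c\,e\psi^{1/2}$.

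Add to them $e$ and a partial isometry $w\in M_\psi$ with $w^*w=e^\perp$ and $ww^*\le e$. The off-diagonal corners of $\eta$ are controlled by $[e,\eta]$. Finally $e^\perp\eta e^\perp=w^*(e\eta e)w+w^*[w,\eta]e^\perp$ and $w^*\psi^{1/2}w=e^\perp\psi^{1/2}$.
\end{proof}

For $M$ of type $\III_\lambda$, $0<\lambda<1$, put $q=\max(1,\lfloor\ell\rfloor)$ and $d=\ell/q<2$. We call \emph{lattice functional} a functional of the form
\[ \varphi=\sum_{\alpha=0}^{q-1}e^{-\alpha d}\,e_\alpha\psi, \]
where $\psi$ is periodic and the $e_\alpha\in M_\psi$ are projections with sum $1$.

\begin{prop}\label{few}
Put $n=2|\Sigma|+4$ and let $\varepsilon>0$. Let $M$ be a full type $\III_\lambda$ factor, $0<\lambda\le1$. Consider the following property of a state $\varphi$: there are $t_0\in[\pi,2\pi]$ and $a_1,\dots,a_n\in M$ with $\|a_j\|_\flat\le1$ and $\|\sigma_{t_0}(a_j)-a_j\|_\flat\le\varepsilon$, such that
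\[ \|\eta\|^2\le C\lambda^{-1/2}\sum_j\|\partial_{a_j}\eta\|^2\qquad\text{for all }\eta\perp\xi. \]
If $\lambda=1$, some state has this property. If $\lambda<1$, every lattice state has it, with $\sigma_{t_0}(a_j)=a_j$. The constant $C$ does not depend on $\varepsilon$.
\end{prop}
\begin{proof}
Let $\lambda=1$. Proposition \ref{slowgap} and Lemma \ref{zigzag} give a state on $M\otimes M_k(\C)\cong M$ and contractions $x_j$, with $\Lip(x_j)$ as small as we wish, whose commutators have a universal gap. By \eqref{smooth}, $\|\partial_{\widetilde x_j}-(L_{x_j}-R_{x_j})\|$ and $\|\sigma_{2\pi}(\widetilde x_j)-\widetilde x_j\|_\flat$ are at most $C\Lip(x_j)$. So we can take $t_0=2\pi$ and $a_j=\frac12\widetilde x_j$, completing the list with zeros.

Let $\lambda<1$ and let $\varphi$ be a lattice state. Put $N=M_\psi$ and discard the indices with $e_\alpha=0$. Apply Lemma \ref{periodicfew} in each corner $e_\alpha Me_\alpha$ and take direct sums. This gives $|\Sigma|+3$ contractions in $M_\varphi$. Next choose distinct $k_\alpha\in\mathcal D$ and unital copies of $M_{k_\alpha}(\C)$ in $e_\alpha Ne_\alpha$, and add the unitaries $\bigoplus_\alpha\pi_{k_\alpha}(g)\in M_\varphi$, $g\in\Sigma$. The $\pi_{k_\alpha}$ are irreducible and inequivalent, so the associated conjugation representation has no nonzero invariant vector in $e_\alpha L^2(M)e_\beta$ for $\alpha\ne\beta$. By \eqref{T}, the $n-1$ elements obtained so far satisfy
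\begin{equation}\label{blocks}
\dist\big(\eta,\operatorname{span}\{e_\alpha\xi\}\big)^2\le C\sum_{j<n}\|\partial_{a_j}\eta\|^2 .
\end{equation}
If $q=1$, we are done with $a_n=0$ and $t_0=2\pi$. Otherwise $1\le d<2$, and we put $t_0=2\pi/d$.

The last element links the blocks. Put $\mu_\alpha=\varphi(e_\alpha)$. Order each pair $\{\alpha,\beta\}$ of distinct indices in such a way that $(\beta-\alpha)d+\ell\Z$ contains a number $r\in[0,\ell/2]$. Choose projections $f_{\alpha\beta}\le e_\beta$ and $f'_{\alpha\beta}\le e_\alpha$ in $N$ with
\[ \varphi(f_{\alpha\beta})=\lambda^{1/2}\mu_\alpha\mu_\beta,\qquad\varphi(f'_{\alpha\beta})=e^r\lambda^{1/2}\mu_\alpha\mu_\beta\le\mu_\alpha\mu_\beta . \]
Since $\sum_\beta\mu_\alpha\mu_\beta=\mu_\alpha$, all these projections can be taken mutually orthogonal. The ratio $\psi(f'_{\alpha\beta})/\psi(f_{\alpha\beta})=e^{r-(\beta-\alpha)d}$ is a power of $\lambda$. So \eqref{eigen} gives a partial isometry $w_{\alpha\beta}$ from $f_{\alpha\beta}$ to $f'_{\alpha\beta}$ with $\sigma_t^\varphi(w_{\alpha\beta})=e^{\ri rt}w_{\alpha\beta}$. Let $a_n$ be the sum of the $w_{\alpha\beta}$. As $r\ge0$ and $r\in d\Z$ for every pair, we have $\|a_n\|_\flat\le1$ and $\sigma_{t_0}(a_n)=a_n$. For $y=\sum_\alpha c_\alpha e_\alpha$,
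\[ \|\partial_{a_n}(y\xi)\|^2=\lambda^{1/2}\sum_{\{\alpha,\beta\}}\mu_\alpha\mu_\beta|c_\alpha-c_\beta|^2=\lambda^{1/2}\|y-\varphi(y)\|_\varphi^2 . \]
Given $\eta\perp\xi$, let $y\xi$ be its projection onto $\operatorname{span}\{e_\alpha\xi\}$. Then $\varphi(y)=0$, so $\lambda^{1/4}\|y\xi\|\le\|\partial_{a_n}\eta\|+2\|\eta-y\xi\|$. We conclude with \eqref{blocks}.
\end{proof}

It remains to go from $n$ elements to two. We store the family in the entries of one matrix, and we use the modular flow to separate this matrix from a diagonal one.

\begin{lem}\label{two}
For every $n$ there are $\varepsilon_n,C_n>0$ with the following property. Let $\varphi$ be a state on a von Neumann algebra $M$, let $\kappa\ge1$ and $t_0\in[\pi,2\pi]$. Let $a_1,\dots,a_n\in M$ satisfy $\|a_j\|_\flat\le1$, $\|\sigma_{t_0}(a_j)-a_j\|_\flat\le\varepsilon_n\kappa^{-1/2}$ and
\[ \|\eta\|^2\le\kappa\sum_j\|\partial_{a_j}\eta\|^2\qquad\text{for all }\eta\perp\xi. \]
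Then there is a state $\omega$ on $M_{n+2}(\C)$, with $e^{-2}\tr\le\omega\le e^2\tr$, such that $\Phi=\varphi\otimes\omega$ has constant $C_n\kappa$.
\end{lem}
\begin{proof}
In this proof $C$ may depend on $n$. Put $m=n+2$, with matrix indices $0,\dots,m-1$. Let $\omega$ be diagonal with weights $\omega_\alpha$ proportional to $e^{2\pi\alpha/(mt_0)}$. Then $\sigma_{t_0}^\omega(e_{\alpha\beta})=e^{2\pi\ri(\alpha-\beta)/m}e_{\alpha\beta}$. Put $a_{\alpha,\alpha+1}=1$ for $0\le\alpha\le n$ and $a_{0,j+1}=a_j$ for $1\le j\le n$. Put $a_{\alpha\beta}=0$ for all other $\alpha\le\beta$, and $a_{\beta\alpha}=(a_{\alpha\beta}^\flat)^*$ for $\alpha<\beta$. Define
\[ A=\sum_{\alpha,\beta}\omega_\beta^{-1/2}a_{\alpha\beta}\otimes e_{\alpha\beta},\qquad D=\sum_\alpha\alpha\,(1\otimes e_{\alpha\alpha}). \]
The vector $A\Phi^{1/2}=\sum a_{\alpha\beta}\xi\otimes e_{\alpha\beta}$ is self-adjoint. So $A^\flat=A^*$, $D^\flat=D$, and both have norm at most $C$.

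The off-diagonal part of any vector $\eta$ has norm at most $\|\partial_D\eta\|$. For a diagonal vector $\eta=\sum_\alpha y_\alpha\otimes\omega_\alpha^{1/2}e_{\alpha\alpha}$, the entries of $\partial_A\eta$ are $a_{\alpha\beta}y_\beta-y_\alpha a_{\alpha\beta}^\flat$. They control first the differences $y_\alpha-y_0$, then the vectors $\partial_{a_j}y_0$, and hence $\dist(y_0,\C\xi)$. Therefore
\begin{equation}\label{AD}
\|\eta\|\le C\sqrt\kappa\,\big(\|\partial_A\eta\|+\|\partial_D\eta\|\big)\qquad\text{for all }\eta\perp\Phi^{1/2}.
\end{equation}
After rescaling $A$ and $D$, this gives property (2).

For property (1), put $B=A+D$ and $\zeta=B\Phi^{1/2}=\Phi^{1/2}B^*$. Let $x\in M\otimes M_m(\C)$ with $\Phi(x)=0$, and put
\[ \eta=x\Phi^{1/2},\qquad s=\|[x,\Phi^{1/2}]\|+\|[x,\zeta]\|. \]
Since $[x,\zeta]=\eta B^*-B\Phi^{1/2}x$, we have $\|\partial_B\eta\|\le Cs$. By \eqref{imag}, $\|\Delta_\Phi^{-\ri t}\eta-\eta\|\le Cs$ for $|t|\le2\pi m$. Hence $\|\partial_{\sigma_t(B)}\eta\|\le Cs$ for these $t$. By the choice of $\omega$,
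\[ \Big\|\frac1m\sum_{k=0}^{m-1}\sigma_{kt_0}(B)-D\Big\|_\flat\le C\varepsilon_n\kappa^{-1/2}. \]
So $\|\partial_D\eta\|$, and then also $\|\partial_A\eta\|$, is at most $Cs+C\varepsilon_n\kappa^{-1/2}\|\eta\|$. If $\varepsilon_n$ is small enough, \eqref{AD} gives $\|\eta\|\le C\sqrt\kappa\,s$.

Finally $\zeta=\zeta^*$ and $\zeta^2\le\|B\|^2\Phi$. The square root is operator monotone, so $\zeta\ge-\|B\|\Phi^{1/2}$. Thus we can take $\xi_1=\Phi^{1/2}$ and $\xi_2=\frac12(\Phi^{1/2}+\zeta/\|B\|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n$ be as in Proposition \ref{few} and put $m=n+2$. If $\lambda=1$, Proposition \ref{few} with $\varepsilon$ small and Lemma \ref{two} give a state with a universal constant on $M\otimes M_m(\C)\cong M$. By Theorem \ref{transitive} and Lemma \ref{transfer}, every state on $M$ has a universal constant.

Let $\lambda<1$ and write $\varphi=\psi(h\,\cdot)$ with $\psi$ periodic, $h\in M_\psi$ and $\lambda\le h\le1$. Round $h$ up to a value in $\{e^{-\alpha d}:0\le\alpha<q\}$ and normalize. This gives a lattice state $\varphi'$ with $e^{-2}\varphi'\le\varphi\le e^2\varphi'$. The algebra $\bigoplus_\alpha e_\alpha M_\psi e_\alpha$ centralizes $\varphi'$ and contains a unital copy of $M_m(\C)$. So $(M,\varphi')=(M_0\otimes M_m(\C),\varphi_0\otimes\tr)$, where $M_0\cong M$ and $\varphi_0$ is again a lattice state. By Proposition \ref{few} and Lemma \ref{two}, a state $\varphi_0\otimes\omega$ lying between $e^{-2}\varphi'$ and $e^2\varphi'$ has constant $C\lambda^{-1/2}$. We conclude with Lemma \ref{transfer}.
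\end{proof}

\section{Optimality and applications}

The lower bounds come from holes in the modular spectrum.

\begin{lem}\label{hole}
Let $\varphi$ be a state and $e\in M_\varphi$ a projection such that the spectrum of $\log\Delta$ on $eL^2(M)e^\perp$ avoids $(-r,r)$. If $\|a\|_\flat\le1$ and $\zeta=a\xi$, then $\|[e,a]\|_\varphi^2=\|[e,\zeta]\|^2\le2e^{-r}$. This applies to every $\zeta\in L^2(M)^+$ with $\zeta^2\le\varphi$.
\end{lem}
\begin{proof}
We have $\Delta^{1/2}\zeta=\xi a$ and $\Delta^{-1/2}\zeta=a^\flat\xi$, and both vectors have norm at most $1$. The two off-diagonal corners of $L^2(M)$ reduce $\Delta$, and on them $\Delta+\Delta^{-1}\ge e^r$. Hence $\|e\zeta e^\perp\|^2+\|e^\perp\zeta e\|^2\le2e^{-r}$. If $\zeta\ge0$ and $\zeta^2\le\varphi$, then $\zeta=a\xi=\xi a^*$ for a contraction $a$.
\end{proof}

\begin{prop}\label{optimal}
Let $M$ be a type $\III_\lambda$ factor, $0<\lambda\le1$. No state satisfies (1) or (2) of Theorem \ref{main} with a single term on the right. There is a state for which (1) or (2) with $n$ terms requires $\kappa\ge\lambda^{-1/2}/(8n)$.
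\end{prop}
\begin{proof}
A single element $a$ commutes with a non-scalar $x$, so (2) fails. Consider a single vector $\xi_1\ne0$ with $\xi_1^2\le\varphi$. If its support is not $1$, take $x$ to be this support. Otherwise there are projections $x_k$ with $\|[x_k,\xi_1]\|\to0$ and $\|x_k\xi_1\|^2\to\frac12\|\xi_1\|^2$. They are given by the Connes--St\o rmer theorem if $\lambda=1$, and by the centralizer of $\xi_1^2$, which is diffuse, if $\lambda<1$. Then $\|x_k-\varphi(x_k)\|_\varphi\ge\inf_c\|(x_k-c)\xi_1\|\to\frac12\|\xi_1\|$, so (1) fails.

For the second assertion, let $\lambda<1$ and take $\psi$ periodic. Let $\varphi$ be proportional to $(e+\lambda^{1/2}e^\perp)\psi$, with $e\in M_\psi$ chosen so that $\varphi(e)=\frac12$. Lemma \ref{hole} applies with $r=\ell/2$, and $x=e$ gives $\frac14\le2n\kappa\lambda^{1/2}$. If $\lambda=1$, take any state with a projection of mass $\frac12$ in its centralizer, and $r=0$.
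\end{proof}

\begin{prop}\label{semifinite}
Let $M$ be an infinite dimensional semifinite factor. Some state on $M$ satisfies neither (1) nor (2), whatever the constant and the number of terms. If $M$ is full and of type $\mathrm I_\infty$ or $\II_\infty$, some other state satisfies both with two terms.
\end{prop}
\begin{proof}
Choose projections $e_k$, $k\ge1$, with sum $1$ and finite traces $t_k$, such that $|\log(2^kt_k)-\log(2^jt_j)|\ge k$ whenever $j\ne k$. This is possible with $t_k$ decreasing fast if $M$ is finite, and increasing fast otherwise. Put $\varphi=\sum_k2^{-k}t_k^{-1}\operatorname{Tr}(e_k\,\cdot)$. For $x=e_k$, the left hand side of (1) or (2) is at least $2^{-k-1}$. By Lemma \ref{hole}, each term on the right is at most $2e^{-k}$. So both inequalities fail for $k$ large. (See also the last proposition of \cite{Ma17}, which contrasts local and global spectral gap in $\II_1$ factors.)

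Now let $M=Q\ovt B(\ell^2(\N))$, where $Q$ is $\C$ or a full $\II_1$ factor. Let $\varphi=\tau\otimes\omega$, with $\omega$ diagonal and $\omega_j$ proportional to $e^{-j}$. Put $c=e^{-1/2}$ and let $S$ be the unilateral shift. Then $S^\flat=c^{-1}S$ and $(S^*)^\flat=cS^*$, and
\[ \eta-cS\eta S^*=e_{00}\eta e_{00}+S\,(\partial_{S^*}\eta)-c\,e_{00}(\partial_S\eta)S^* . \]
The map $\eta\mapsto\eta-cS\eta S^*$ is invertible, and its inverse sends $L^2(Q)\otimes e_{00}$ onto $L^2(Q)\otimes\omega^{1/2}$. So $\partial_S\eta$ and $\partial_{S^*}\eta$ control the distance from $\eta$ to $L^2(Q)\otimes\omega^{1/2}$. Add finitely many contractions of $Q$ given by Connes' theorem \cite[Theorem 4.1]{Ma16}. After rescaling, the hypotheses of Lemma \ref{two} hold with $t_0=2\pi$ and some $\kappa$. This gives the required state on a matrix algebra over $M$, which is isomorphic to $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ultra}]
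Theorem \ref{main} gives vectors $\xi_{1,i},\xi_{2,i}\in L^2(M_i)^+$ which satisfy (1) for $\varphi_i$ with a common constant. Write $\xi_{k,i}=a_{k,i}\varphi_i^{1/2}=\varphi_i^{1/2}a_{k,i}^*$ with $\|a_{k,i}\|\le1$. In the standard form of the Groh--Raynaud ultraproduct, the vector $\xi_k=(\xi_{k,i})^\omega$ is then supported on both sides by the support of $(\varphi_i)^\omega$. By \cite{AH14}, it belongs to the standard form of the Ocneanu ultraproduct. Inequality (1) passes to the limit along $\omega$. A bounded centralizing net asymptotically commutes with $\xi_1$ and $\xi_2$, so it is asymptotically scalar. In particular the center is trivial, and the ultraproduct is a full factor.
\end{proof}

\end{document}
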